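# A Randomized FPTAS for Constrained Spanning Trees and Other Problems

Claude

*Autonomous unpublished manuscript*

## Abstract

In the Constrained Spanning Tree problem every edge has a cost and a length, and one seeks a cheapest spanning tree whose length respects a hard budget. The published approximation schemes take time exponential in $1/\epsilon$, and the existence of a fully polynomial scheme is a long-standing question. We give a randomized fully polynomial scheme. It never violates the budget, and it applies to the bases of any linear matroid. The main step is a randomized polynomial time algorithm that finds a shortest base of exactly prescribed cost, with costs in unary and lengths in *binary*. As a consequence, the smallest $\epsilon$-Pareto set for bi-objective spanning trees can be approximated within the optimal factor 2 in randomized fully polynomial time. For any fixed number of objectives, we also compute in randomized fully polynomial time an $\epsilon$-Pareto set that is exact in one objective.

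# 1 Introduction

The designer of a network usually has to balance several quantities, and these seldom have the same status. Some are preferences, where being one percent off the optimum does little harm. Others are limits, such as the available capital or material, and a design that exceeds them cannot be built. The simplest model of this situation is the *Constrained Spanning Tree* (*CST*) problem: given a graph whose edges have costs and lengths, find a spanning tree of minimum cost among those of total length at most $L$.

The problem was shown to be weakly NP-hard in 1982 [AAN]. Its relatives, knapsack and the restricted shortest path problem, have fully polynomial time approximation schemes (FPTAS) based on dynamic programming. For *CST*, Ravi and Goemans [RG] gave a polynomial time approximation scheme using Lagrangian relaxation. Hassin and Levin [HL] improved the running time to a fixed polynomial in the input size times a factor exponential in $1/\epsilon$. Polynomial dependence on $1/\epsilon$ is known if the budget may be exceeded by a factor $1+\epsilon$ [PY, HCP].

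The difference between a hard and a soft budget also matters when one wants the whole trade-off between cost and length. A routine for the soft version yields an approximate trade-off curve with at most 3 times the minimum number of points [VY]. Diakonikolas and Yannakakis [DY] showed that a routine for the hard version yields the factor 2, and that a smaller factor is NP-hard for spanning trees. They left open whether *CST* has an FPTAS, and with it whether their factor can be attained in fully polynomial time [DY, Section 3.3].

Later work studied the question for matroids. Doron-Arad, Kulik and Shachnai gave an FPTAS for budgeted independent sets in laminar matroids [DKS1]. They also proved that no FPTAS, even a randomized one, exists for matroids given by an independence oracle [DKS2]; see also [DSS]. For graphs and linear matroids, determinants decide in pseudopolynomial time whether some base has exactly a given cost [BP, CGM]. An FPTAS needs the *shortest* such base, and the lengths cannot be rounded. Eisenbrand, Rohwedder and Węgrzycki [ERW] point out that the algebraic methods do not handle this optimization, even for graphs.

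We show in this paper that the shortest base of a given cost can be found in randomized time polynomial in the magnitude of the costs and in the *number of bits* of the lengths. This gives a randomized FPTAS for *CST* and for its analogue in every linear matroid.

We place the lengths in the exponent of a formal variable $s$. The bases of the given cost are then enumerated by a sum of $N$ determinants, and the optimum is the lowest power of $s$ in this sum. The determinants may cancel through exponentially many powers of $s$, so we can neither expand nor truncate them. Instead we introduce the bits of the lengths one at a time, and keep a few leading coefficients of the *sum* only, viewed as a function of a matrix argument. Two facts make this possible. First, the values of the function on all matrices within rank distance $O(\log N)$ of a random matrix can be stored in a table of polynomial size. Second, these values determine the values at the next distance, which is all that an update requires. Neither step loses precision, however deep the cancellation is.

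Several ingredients come from earlier work. The sum of determinants is that of [BP, CGM]. Bit scaling goes back to [EK], and Hirai and Ikeda [HI] used it, by squaring a formal variable and truncating, to compute degrees of noncommutative determinants. Lemma 3.5 adapts to power series the method for learning multiplicity automata [BB+, KS], known in numerical analysis as tensor cross interpolation [OT]. We use the random self-reduction of [BF]. The dimension count in Lemma 3.8 was suggested by rank concentration [ASS] and by Green's hyperplane restriction theorem [Gre].

Section 2 contains the definitions and three elementary facts. Section 3 solves the exact problem. Section 4 derives the approximation scheme and its consequences for two objectives, and Section 5 treats any fixed number of objectives.

# 2 Definitions and Background

Let $A$ be an $r\times n$ matrix, $r\ge1$, over the rationals or over an explicitly given finite field. We call the indices in $[n]=\{1,\dots,n\}$ *elements*, and write $A_B$ for the submatrix with column set $B$. A *base* is an $r$-set $B$ with $\det A_B\ne0$. The spanning trees of a connected graph are the bases of its incidence matrix over $GF(2)$ with one row deleted.

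Every element $e$ has a rational *length* $\ell(e)$ and a nonnegative rational *cost* $c(e)$. Both extend additively to sets, and $|I|$ denotes the binary size of an instance. We consider two problems.

- *Exact problem.* The costs are integers. Given an integer $b$, find a base of minimum length among those with $c(B)=b$, or report that there is none.
- *Restricted problem.* Given $L$ and $\epsilon\in(0,1)$, find a base with $\ell(B)\le L$ whose cost is at most $1+\epsilon$ times the minimum over all such bases, or report that there is none.

A *randomized FPTAS* for the Restricted problem runs in time polynomial in $|I|$ and $1/\epsilon$. It always returns a base within the budget if one exists, and it meets the cost guarantee with probability at least $3/4$.

Suppose that there are $d$ positive objectives, all to be minimized. A set of bases is an *$\epsilon$-Pareto set* if, for every base $B^*$, it contains a base that is at most a factor $1+\epsilon$ worse than $B^*$ in each objective. The minimum size of such a set is denoted $\mathrm{OPT}_\epsilon$. The set is *one-exact* [HB+] if the factor for the first objective is 1.

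*Power series.* Let $F$ be a finite field with $q$ elements, $R=F[[s]]$ the ring of formal power series, and $K$ its field of fractions. A series is invertible in $R$ exactly when its constant term is nonzero. The $R$-module $\Lambda$ generated by the rows of a finite matrix over $R$ is free, and its rank is the rank of the matrix over $K$. By Nakayama's lemma, elements of $\Lambda$ generate $\Lambda$ if their images span the $F$-vector space $\Lambda/s\Lambda$. To know a series *to precision $P$* is to know it modulo $s^P$.

**Fact 2.1** ([Sch, Zip]). *A nonzero polynomial over $F$ of total degree at most $a$ vanishes at a uniformly random point with probability at most $a/q$.*

**Fact 2.2.** *Fix all but $a$ columns of a square matrix over $K$. View its determinant as an array whose rows are indexed by the values of $i$ of the free columns, and whose columns are indexed by the values of the other $a-i$. This array has rank at most $\binom ai$. The same holds with free rows in place of free columns.*

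*Proof.* If the fixed columns are dependent, the array is zero. Otherwise, apply an invertible linear map that sends them to unit vectors. The determinant becomes a constant times an $a\times a$ determinant, each column of which depends on one free column. Laplace expansion along $i$ columns writes it as a sum of $\binom ai$ arrays of rank at most one. ∎

**Fact 2.3.** *Let $M$ be a matrix over $R$. Suppose that row $i$ is an $R$-linear combination of the rows in a set $\mathcal I$, and column $j$ is an $R$-linear combination of the columns in a set $\mathcal J$. Then the system*
$$\sum_{\alpha\in\mathcal I}\mu_\alpha M[\alpha,\beta]\equiv M[i,\beta]\pmod{s^P},\qquad\beta\in\mathcal J,$$
*has a solution $\mu\in R^{\mathcal I}$, and every solution also satisfies the congruence for $\beta=j$.*

*Proof.* The hypothesis on row $i$ supplies a solution. The hypothesis on column $j$ makes the congruence for $j$ an $R$-linear combination of those for $\mathcal J$. ∎

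Given its entries to precision $P$, this system is a linear system over $F$ in $|\mathcal I|P$ unknowns, and Gaussian elimination solves it.

# 3 The Exact Problem

We prove a more general statement: a linear function can be minimized over the support of any sum of determinants.

**Theorem 3.1.** *There is a randomized polynomial time algorithm for the following task. The input consists of $r\times n$ matrices $A_1,\dots,A_N$ over a finite field and lengths $\ell(e)$ in binary. Let*
$$a_B=\sum_{j=1}^N\det (A_j)_B,\qquad \mathcal B=\{B\subseteq[n]:|B|=r,\ a_B\ne0\}.$$
*The algorithm returns a member of $\mathcal B$ or NO. If $\mathcal B\neq\emptyset$, then with probability at least $3/4$ it returns a member of minimum length.*

By repeating the algorithm and keeping the shortest answer, the failure probability can be made exponentially small.

**Corollary 3.2.** *The Exact problem can be solved in randomized time polynomial in $|I|$ and $\max_e c(e)$. Any set returned is a base of cost $b$.*

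*Proof.* Let $N=c([n])+1$. We may assume $0\le b<N$. Suppose first that the field is finite, and extend it if necessary so that it has distinct elements $\theta_1,\dots,\theta_N$. Solve the Vandermonde system that requires $\sum_j\lambda_j\theta_j^i$ to be 1 for $i=b$ and 0 for every other $i\in\{0,\dots,N-1\}$. Obtain $A_j$ from $A$ by multiplying each column $e$ by $\theta_j^{c(e)}$ and the first row by $\lambda_j$. Then $a_B=\det A_B$ if $c(B)=b$, and $a_B=0$ otherwise. Apply Theorem 3.1.

If $A$ is rational, clear denominators and compute a polynomially bounded $\beta$ such that all $r\times r$ minors have absolute value below $2^\beta$. Solve the problem modulo each of the first $\beta$ primes and keep the shortest answer. Every base modulo a prime is a base over the rationals, and one of these primes does not divide the determinant of a fixed optimal base. ∎

The rest of the section proves Theorem 3.1. Section 3.1 sets up the scaling and identifies the obstacle. Sections 3.2 and 3.3 give the two routines that overcome it. The algorithm is stated in Section 3.4 and analyzed in Section 3.5.

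Throughout, $k$ is the least integer with $(3/2)^k>N$, and
$$t=2k-1,\qquad D=2^tN.$$
Since $2^{k-1}\le(3/2)^{2(k-1)}\le N^2$, we have $D\le2N^5$ and $\binom{3k}k\le8N^6$.

We make three normalizations.

1. We assume $r\ge2k$. To arrange this, replace each $A_j$ by the block diagonal matrix with blocks $A_j$ and $I_{2k}$, and give the new elements length 0. They belong to every member of $\mathcal B$.
2. We assume that the lengths are nonnegative integers and that the optimal value identifies an optimal set. All members of $\mathcal B$ have the same size, so we can scale and shift the lengths to be nonnegative integers. We then replace $\ell(e)$ by $2^n\ell(e)+2^{e-1}$. The last $n$ bits of the new optimum are the indicator vector of a set that is optimal for the old lengths. Let $m$ be the number of bits of the new lengths.
3. We assume that $q=|F|$ exceeds a polynomial in $n,N,m$ that is fixed in Section 3.5. If the given field is smaller, an extension of polynomial size can be found by exhaustive search. This does not change $\mathcal B$.

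## 3.1 Scaling, and Why Truncation Is Not Enough

For an $n\times r$ matrix $X$, let $X^B$ be the submatrix with row set $B$. Let $X^{-e}$ be $X$ with row $e$ replaced by zeros.

**Definition 3.3.** An *$N$-form* is a function $\omega:F^{n\times r}\to R$ that can be written as $\omega(X)=\sum_{j=1}^N\det(C_jX)$ with $C_1,\dots,C_N\in K^{r\times n}$.

Only the sum must lie in $R$. The summands may have poles of any order at $s=0$. An $N$-form is multilinear and alternating in the columns of $X$, and $\omega(Xh)=\omega(X)\det h$ for $h\in F^{r\times r}$.

Suppose $\mathcal B\ne\emptyset$. For a vector $w$ of $n$ nonnegative integers, let $\mathrm{opt}(w)=\min_{B\in\mathcal B}w(B)$ and
$$\omega_w(X)=\sum_{B\in\mathcal B}a_B\,s^{\,w(B)-\mathrm{opt}(w)}\det X^B .$$
We write $1_e$ for the $e$-th unit vector.

**Fact 3.4.** *We have the following.*

1. *$\omega_w$ is an $N$-form, and $\omega_0(X)=\sum_j\det(A_jX)$.*
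2. *$\mathrm{opt}(2w)=2\,\mathrm{opt}(w)$, and $\omega_{2w}(X)$ is obtained from $\omega_w(X)$ by substituting $s^2$ for $s$.*
3. *The number $\delta=\mathrm{opt}(w+1_e)-\mathrm{opt}(w)$ is 0 or 1, and*
$$s^\delta\,\omega_{w+1_e}(X)=s\,\omega_w(X)+(1-s)\,\omega_w(X^{-e}).$$
4. *For uniformly random $U\in F^{n\times r}$, the constant term of $\omega_w(U)$ is zero with probability at most $r/q$.*

*Proof.* 1. By the Cauchy–Binet formula,
$$\omega_w(X)=s^{-\mathrm{opt}(w)}\sum_j\det\big(A_j\,\mathrm{diag}(s^{w(1)},\dots,s^{w(n)})\,X\big).$$
The factor $s^{-\mathrm{opt}(w)}$ can be absorbed in the first row of each matrix.

2. This is immediate from the definition.

3. Every $w(B)$ grows by 0 or 1. The minor of $X^{-e}$ on $B$ is zero if $e\in B$, and equals $\det X^B$ otherwise. So the right-hand side multiplies the terms with $e\in B$ by $s$ and leaves the others unchanged.

4. Distinct minors $\det X^B$ have no monomial in common. The constant term of $\omega_w(X)$ is therefore a nonzero polynomial of degree $r$ in $X$. ∎

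Starting from $w=0$, we can reach $w=\ell$ in $m$ phases, each consisting of one doubling and at most $n$ increments. A doubling doubles the precision, and an increment reduces it by at most one. So precision $O(n)$ suffices throughout, provided that we have a representation of $\omega_w$ that supports the increments.

The two obvious representations fail. Truncating the individual determinants loses the answer. For example, take three parallel edges with costs $0,1,2$ and lengths $0,W,0$, and let $b=1$. The determinants of Corollary 3.2 are proportional to $x_1+\theta_js^Wx_2+\theta_j^2x_3$, and the only term that survives the summation lies at depth $W$. Storing the values of $\omega_w$ at a few matrices avoids this. But each increment asks for two old values per new value, so the number of matrices grows exponentially.

We therefore use the fact that $X^{-e}-X$ has rank at most one. For $U\in F^{n\times r}$, define
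$$\mathrm{Ball}(U,i)=\{X\in F^{n\times r}:\mathrm{rank}(X-U)\le i\}.$$
The values of $\omega_w$ on $\mathrm{Ball}(U,t+1)$ give those of $s^\delta\omega_{w+1_e}$ on $\mathrm{Ball}(U,t)$. It remains to store an $N$-form on the smaller ball and to extend it to the larger one.

## 3.2 Storing a Ball

Call a function $g:(F^p)^t\to R$ *multi-affine* if it is $F$-affine in each of its $t$ vector arguments. For $0<i<t$, let $G_i$ be the matrix of values of $g$ whose rows are indexed by the first $i$ arguments and whose columns are indexed by the last $t-i$. We say that $g$ has *width at most $D$* if every $G_i$ has rank at most $D$ over $K$.

A *frame* is a sequence $y^1,\dots,y^D\in(F^p)^t$. Subscripts such as $y_{\le i}$ denote subtuples. The *test set* of the frame is
$$H=\{(y^\alpha_{<i},\,v,\,y^\beta_{>i}) :\ i\in[t],\ \alpha,\beta\in[D],\ v\text{ is zero or a unit vector}\}.$$
It has at most $tD^2(p+1)$ members. The frame is *good for $g$* if, for each $0<i<t$, every row of $G_i$ is an $R$-linear combination of the rows $y^\alpha_{\le i}$, and every column is an $R$-linear combination of the columns $y^\beta_{>i}$.

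**Lemma 3.5.** *Let $g$ be multi-affine of width at most $D$.*

*a. A uniformly random frame fails to be good for $g$ with probability at most $2t^2D/q$.*

*b. Given a good frame and the values of $g$ on its test set to precision $P$, any value $g(x)$ can be computed to precision $P$ with $\mathrm{poly}(p,t,D,P)$ field operations.*

*Proof.* a. Fix $i$, and let $\Lambda$ be the module generated by the rows of $G_i$. The space $\Lambda/s\Lambda$ has dimension at most $D$. The image of row $x$ in this space is a multi-affine function of $x$, and these images span the space.

Given a proper subspace, choose a nonzero linear functional that vanishes on it. Its value on the image of row $x$ is a nonzero polynomial in $x$ of degree at most $t$. So the image of a random row lies in the subspace with probability at most $t/q$. It follows that the images of $D$ independent random rows span $\Lambda/s\Lambda$, except with probability at most $Dt/q$. When they do, the rows generate $\Lambda$. The same argument applies to columns, and we take a union bound over $i$.

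b. For $i=0,\dots,t-1$ we compute coefficients $\mu^i_\alpha$ such that
$$g(x_{\le i},z)\equiv\sum_\alpha\mu^i_\alpha\,g(y^\alpha_{\le i},z)\pmod{s^P}\quad\text{for all }z\in(F^p)^{t-i}.\tag{1}$$
For $i=0$ take $\mu^0=(1,0,\dots,0)$. Given $\mu^{i-1}$, we have for every $\beta$
$$g(x_{\le i},y^\beta_{>i})\equiv\sum_\alpha\mu^{i-1}_\alpha\,g(y^\alpha_{<i},x_i,y^\beta_{>i})\pmod{s^P}.$$
The right-hand side can be computed from the test values, because $g$ is affine in its $i$-th argument. If $i=t$, this is the desired value $g(x)$. Otherwise we now know row $x_{\le i}$ of $G_i$ on the columns of the frame. We also know the rows of the frame on these columns, again by affinity. Solve the system of Fact 2.3 and call the solution $\mu^i$. Since the frame is good, Fact 2.3 applies to every column of $G_i$, which gives (1). ∎

Every matrix in $\mathrm{Ball}(U,t)$ can be written as $U+Z\Phi^T$ with $Z\in F^{n\times t}$ and $\Phi\in F^{r\times t}$. We regard $Z$ and $\Phi$ as $t$-tuples of columns. We have no useful bound on the width in all $2t$ columns together, but each half is narrow once the other is fixed.

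**Lemma 3.6.** *Let $\omega$ be an $N$-form and $f(Z,\Phi)=\omega(U+Z\Phi^T)$. For every fixed $\Phi$, the function $f(\cdot,\Phi)$ is multi-affine of width at most $D$. So is $f(Z,\cdot)$ for every fixed $Z$.*

*Proof.* By the Schur complement formula,
$$\det\big(C_j(U+Z\Phi^T)\big)=\det\begin{pmatrix}C_jU&-C_jZ\\ \Phi^T&I_t\end{pmatrix}.$$
When $\Phi$ is fixed, only the last $t$ columns vary, and each is an affine function of one column of $Z$. When $Z$ is fixed, only the last $t$ rows vary, and each is an affine function of one column of $\Phi$. In both cases Fact 2.2 shows that each of the $N$ summands contributes rank at most $2^t$ to each $G_i$. ∎

A *table* for $\omega$ at precision $P$ consists of a frame in $(F^n)^t$ with test set $H$, a frame in $(F^r)^t$ with test set $H'$, and the values $f(Z,\Phi)$ to precision $P$ for all $(Z,\Phi)\in H\times H'$. We call the corresponding matrices $U+Z\Phi^T$ the *points* of the table. A table is read by applying Lemma 3.5(b) in one half and then in the other.

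> **Routine** Lookup$(X)$, for $X\in\mathrm{Ball}(U,t)$
> Write $X=U+Z\Phi^T$ by Gaussian elimination.
> **For** each $\Phi'\in H'$, compute $f(Z,\Phi')$ from the values of $f(\cdot,\Phi')$ on $H$.
> Compute $f(Z,\Phi)$ from the values of $f(Z,\cdot)$ on $H'$, and **return** it.

Call an invocation of Lookup *safe* if the first frame is good for every $f(\cdot,\Phi')$ with $\Phi'\in H'$, and the second frame is good for $f(Z,\cdot)$.

**Proposition 3.7.** *On a correct table, a safe invocation returns $\omega(X)$ to precision $P$. If the two frames are uniformly random, independent of each other and of $(\omega,U,X)$, then the invocation is unsafe with probability at most $2t^2D\,\big(tD^2(r+1)+1\big)/q$.*

*Proof.* The first statement follows from Lemmas 3.5(b) and 3.6. Safety consists of at most $|H'|+1$ requirements. In each of them, the function is independent of the frame that must be good for it, so Lemma 3.5(a) applies. ∎

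## 3.3 Extending a Ball

We now show that a value at distance $t+1=2k$ from a random center can be recovered as the only missing entry of a low-rank matrix of polynomial size.

Given vectors $u_1,\dots,u_{2k},x_1,\dots,x_{2k}\in F^n$ and a matrix $Y\in F^{n\times(r-2k)}$, form the $n\times3k$ matrices
$$V=(u_1,\dots,u_{2k},x_1,\dots,x_k),\qquad W=(u_1,\dots,u_{2k},x_{k+1},\dots,x_{2k}).$$
Let $M$ be the matrix with rows and columns indexed by the $k$-subsets of $[3k]$ and with entries
$$M[S,T]=\omega(V_S,W_T,Y).\tag{2}$$
Let $S_0=\{2k+1,\dots,3k\}$. Then $M[S_0,S_0]=\omega(x_1,\dots,x_{2k},Y)$, and every other entry has some $u_i$ among its arguments.

**Lemma 3.8.** *Let $\omega$ be an $N$-form and $q\ge6k$. Let the $u_i$, the $x_i$ and $Y$ be independent and uniformly random. With probability at least $1-4k/q$, row $S_0$ of $M$ is an $R$-linear combination of the other rows, and column $S_0$ is an $R$-linear combination of the other columns.*

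*Proof.* Interchanging the first two blocks of arguments in (2) multiplies all entries by the same sign. So it suffices to show that the statement about rows fails with probability at most $2k/q$.

Fix $Y$. A *relation* of a matrix $V\in F^{n\times3k}$ is a vector $\rho=(\rho_S)$ over $K$, indexed by the $k$-subsets of $[3k]$, such that
$$\sum_S\rho_S\,\omega(V_S,Q,Y)=0\quad\text{for all }Q\in F^{n\times k}.$$
It is enough to find a relation with all coordinates in $R$ and with $\rho_{S_0}$ invertible in $R$.

Apply Fact 2.2 to each of the $N$ summands of $\omega$, with $2k$ free columns. It shows that the functions $Q\mapsto\omega(V_S,Q,Y)$ span a $K$-space of dimension at most $N\binom{2k}k$. The number of these functions is
$$\binom{3k}k\ \ge\ \Big(\frac32\Big)^k\binom{2k}k\ >\ N\binom{2k}k .$$
Hence every $V$ has a nonzero relation. For each $V$ fix one, $\rho(V)$, multiplied by the power of $s$ that puts all its coordinates in $R$ and gives at least one of them a nonzero constant term.

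Now let $V$ be uniform, and let $g$ be an independent uniformly random invertible $3k\times3k$ matrix over $F$. Then $V'=Vg^{-1}$ is also uniform, so it suffices to prove the claim for $V'$. Since $V=V'g$ and $\omega$ is alternating and multilinear,
$$\omega(V_S,Q,Y)=\sum_{S'}\det g[S',S]\;\omega(V'_{S'},Q,Y),$$
where $g[S',S]$ is the submatrix with rows $S'$ and columns $S$. Therefore
$$\rho'_{S'}=\sum_S\det g[S',S]\;\rho(V)_S$$
defines a relation of $V'$ with coordinates in $R$.

Condition on $V$. The constant term of $\rho'_{S_0}$ is a nontrivial $F$-linear combination of the minors $\det g[S_0,S]$. It is thus a nonzero polynomial of degree $k$ in the entries of $g$. A uniformly random matrix is a zero of this polynomial with probability at most $k/q$, and is invertible with probability at least $1-3k/q\ge1/2$. So $\rho'_{S_0}$ fails to be invertible with probability at most $2k/q$. ∎

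The relation $\rho$ is never computed. The decomposition of $\omega$ into determinants serves only to bound a dimension, which is why the poles of the summands do no harm.

The following routine reduces an arbitrary query to random ones by passing a random curve through it.

> **Routine** Evaluate$(X)$, for $X\in\mathrm{Ball}(U,2k)$
> Write $X=U+Z\Phi^T$ with $Z\in F^{n\times2k}$ and $\Phi\in F^{r\times2k}$.
> Draw fresh uniformly random matrices $Z',\Phi'$ of the same sizes.
> **For** each of $2r+1$ fixed distinct nonzero values $\tau\in F$ **do**
> { $Z_\tau=Z+\tau Z'$; $\ \Phi_\tau=\Phi+\tau\Phi'$;
> &emsp;from $\Phi_\tau$ alone, compute an invertible $r\times r$ matrix $h$ with $\Phi_\tau^Th=(I_{2k}\ \ 0)$;
> &emsp;write $Uh=(u_1,\dots,u_{2k},Y)$, and let $x_i$ be $u_i$ plus the $i$-th column of $Z_\tau$;
> &emsp;obtain all entries of the matrix (2), except $M[S_0,S_0]$, by Lookup;
> &emsp;obtain $M[S_0,S_0]$ by Fact 2.3, with $\mathcal I$ and $\mathcal J$ consisting of all $S\ne S_0$;
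> &emsp;$p(\tau)=M[S_0,S_0]/\det h$; }
> Interpolate $p$ as a polynomial of degree at most $2r$, and **return** $p(0)$.

The entries are obtained from Lookup as follows. In an entry other than $M[S_0,S_0]$, some $u_i$ occurs among the first $2k$ arguments. Swap it into position $i$, which changes at most the sign. The resulting matrix $X'$ agrees with $Uh$ in all but at most $2k-1=t$ columns. Hence $X'h^{-1}\in\mathrm{Ball}(U,t)$, and $\omega(X')=\omega(X'h^{-1})\det h$.

Call an invocation of Evaluate *safe* if, for every $\tau$, the matrix $\Phi_\tau$ has rank $2k$ and the conclusion of Lemma 3.8 holds.

**Proposition 3.9.** *If an invocation of Evaluate is safe and its calls to Lookup are correct to precision $P$, then it returns $\omega(X)$ to precision $P$. If $\omega$ is fixed and $U$ is uniformly random, then the invocation is unsafe with probability at most $6k(2r+1)/q$. This holds even when $X$ depends on $U$.*

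*Proof.* We have $(U+Z_\tau\Phi_\tau^T)h=(x_1,\dots,x_{2k},Y)$. By safety and Fact 2.3, $p(\tau)\equiv\omega(U+Z_\tau\Phi_\tau^T)\pmod{s^P}$. This is a polynomial in $\tau$ of degree at most $2r$, and its value at 0 is $\omega(X)$. Interpolation uses coefficients from $F$ only, so it loses no precision.

For the probability bound, fix $\tau\ne0$. Whatever $U$ and $X$ are, the pair $(Z_\tau,\Phi_\tau)$ is uniform. Thus $U$, $Z_\tau$ and $\Phi_\tau$ are independent and uniform. By Fact 2.1, $\Phi_\tau$ has rank below $2k$ with probability at most $2k/q$. Condition on any $\Phi_\tau$ of rank $2k$; this fixes $h$. Then $Uh$ and $Z_\tau$ are independent and uniform, and hence so are the $u_i$, the $x_i$ and $Y$. Apply Lemma 3.8 and sum over $\tau$. ∎

## 3.4 Algorithm Description

The algorithm chooses one random center $U$ and keeps it to the end. It maintains a vector $w$, the number $v=\mathrm{opt}(w)$, and a table for $\omega_w$. At each increment it builds a new table on fresh frames, using Evaluate on the old table. If some step cannot be carried out, for instance because a linear system has no solution, the algorithm returns NO.

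> **Algorithm Scaling**
> Draw $U\in F^{n\times r}$ uniformly at random.
> **If** $\sum_j\det(A_jU)=0$ **then return** NO.
> $w=0$; $\ v=0$; $\ P=n+1$;
> Draw two random frames and fill in a table for $\omega_0(X)=\sum_j\det(A_jX)$.
> **For** $i=m-1$ **down to** $0$ **do**
> { substitute $s^2$ for $s$ in all values of the table; $\ w=2w$; $\ v=2v$; $\ P=2P$;
> &emsp;**For** each $e$ such that bit $i$ of $\ell(e)$ is 1 **do**
> &emsp;{ draw two fresh random frames for a new table;
> &emsp;&emsp;for $X=U$ and for each point $X$ of the new table, compute from the old table
> &emsp;&emsp;&emsp;$\gamma(X)=s\cdot\text{Evaluate}(X)+(1-s)\cdot\text{Evaluate}(X^{-e})$;
> &emsp;&emsp;$\delta=0$ if $\gamma(U)$ has a nonzero constant term, and $\delta=1$ otherwise;
> &emsp;&emsp;store the values $\gamma(X)/s^\delta$ to precision $P-1$, and discard the old table;
> &emsp;&emsp;$w=w+1_e$; $\ v=v+\delta$; $\ P=P-1$; }
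> &emsp;truncate the table to precision $P=n+1$; }
> Let $B$ be the set encoded by the last $n$ bits of $v$.
> **If** $|B|=r$ and $a_B\ne0$ **then return** $B$ **else return** NO.

## 3.5 Analysis

Every point $X$ of a table lies in $\mathrm{Ball}(U,t)$, so both $X$ and $X^{-e}$ are valid arguments of Evaluate. In each phase the precision rises to $2n+2$ and then falls by at most $n$, so the truncation to $n+1$ is possible.

There are at most $mn$ increments. A table has at most $t^2D^4(n+1)^2$ points, each of which needs two calls to Evaluate. Each of these makes at most $(2r+1)\binom{3k}k^2$ calls to Lookup. All linear systems have polynomial size. Thus the number of field operations is bounded by a polynomial in $n,N,m$ that does not depend on $q$.

The last line ensures that any set returned lies in $\mathcal B$. Assume from now on that $\mathcal B\ne\emptyset$.

The sequence of vectors $w$, and hence of forms $\omega_w$, is determined by the input. The arguments of Evaluate and Lookup are determined by the input and the random choices, and do not depend on the values stored in the tables. We may therefore make all random choices in advance, and define the safety of each invocation with respect to the true form $\omega_w$ at that point. Call the random choices *good* if

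1. $\omega_w(U)$ has a nonzero constant term for every $w$ in the sequence,
2. every invocation of Evaluate is safe, and
3. every invocation of Lookup is safe.

**Lemma 3.10.** *The random choices are good with probability at least $1-\mathrm{poly}(n,N,m)/q$.*

*Proof.* Each of the three conditions concerns polynomially many events. Those of the first are bounded by Fact 3.4(4), and those of the second by Proposition 3.9. For the third, the argument of a call to Lookup is determined by $U$, the element $e$, the frames of the *new* table, and the fresh matrices drawn by Evaluate. All of these are independent of the frames of the *old* table, which is the one being read. So Proposition 3.7 applies. ∎

We fix the lower bound on $q$ so that this probability is at least $3/4$, and so that $q\ge\max\{6k,\,2r+2\}$.

**Lemma 3.11.** *Suppose that the random choices are good. Then initially, and after every doubling and every increment, $v=\mathrm{opt}(w)$ and the table holds the values of $\omega_w$ to precision $P$.*

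*Proof.* By the first condition the algorithm does not stop at its initial test, and the first table is correct by Fact 3.4(1).

If two series agree modulo $s^P$, then after substituting $s^2$ for $s$ they agree modulo $s^{2P}$. With Fact 3.4(2), this shows that a doubling preserves the statement.

Consider an increment, and let $\delta^*=\mathrm{opt}(w+1_e)-\mathrm{opt}(w)$. By Propositions 3.7 and 3.9, all calls to Evaluate are correct to precision $P$. By Fact 3.4(3),
$$\gamma(X)\equiv s^{\delta^*}\omega_{w+1_e}(X)\pmod{s^P}$$
for every $X$ considered. Since $\omega_{w+1_e}(U)$ has a nonzero constant term, the algorithm sets $\delta=\delta^*$. So $v$ is updated correctly, and the new table is correct to precision $P-1$. ∎

At the end $w=\ell$ and $v=\mathrm{opt}(\ell)$. By the second normalization, the set read from $v$ is optimal. This completes the proof of Theorem 3.1. ∎

# 4 Two Objectives

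## 4.1 The Approximation Scheme

With Corollary 3.2 in hand, we can round the costs in the usual way and leave the lengths untouched.

**Lemma 4.1.** *In randomized time polynomial in $|I|$ and $1/\epsilon$, one can compute a list of bases that has the following property with probability at least $3/4$. For every base $B^*$, the list contains a base $B$ with*
$$\ell(B)\le\ell(B^*)\quad\text{and}\quad|c(B)-c(B^*)|\le\epsilon\,c(B^*).$$

*Proof.* Do the following for each value $C$ that occurs as the cost of an element. Replace the columns of cost above $C$ by zero columns, with rounded cost 0. Give every other element the rounded cost $c'(e)=\lfloor r\,c(e)/(\epsilon C)\rfloor\le r/\epsilon$, or $c'(e)=0$ if $C=0$. For each integer $b$ with $0\le b\le r^2/\epsilon$, solve the Exact problem for $c'$ and $b$, and add the answer to the list. Repeat each call often enough that all calls succeed together with probability at least $3/4$.

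Given $B^*$, let $C$ be the largest cost of one of its elements, and let $b=c'(B^*)$. The corresponding call returns a base $B$ with $\ell(B)\le\ell(B^*)$ and $c'(B)=b$. Put $\eta=\epsilon C/r$. Both $c(B)$ and $c(B^*)$ lie in $[\eta b,\ \eta b+\eta r]$, so they differ by at most $\epsilon C\le\epsilon\,c(B^*)$. ∎

**Theorem 4.2.** *The Constrained Spanning Tree problem has a randomized FPTAS. So does the Restricted problem for the bases of any matrix over the rationals or a finite field.*

*Proof.* Find a base of minimum length by the greedy algorithm. If there is no base, or if this one exceeds the budget, the instance is infeasible. Otherwise add it to the list of Lemma 4.1, and return the cheapest listed base that respects the budget. The cost guarantee follows by taking $B^*$ to be optimal. ∎

## 4.2 Applications

We use two results of [DY]. First, an $\epsilon$-Pareto set of size at most $2\,\mathrm{OPT}_\epsilon$ can be computed in time polynomial in $|I|$ and $1/\epsilon$, given a routine for the Restricted problem with tolerance $\Theta(\epsilon)$ [DY, Lemma 3.5 and Theorem 3.13]. Second, for bi-objective spanning trees it is NP-hard to decide whether $\mathrm{OPT}_\epsilon=1$ [DY, Theorem 3.2 and Remark 3.3]. Combining them with Theorem 4.2, amplified so that all calls succeed together, gives the following.

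**Corollary 4.3.** *For the bi-objective spanning tree problem, an $\epsilon$-Pareto set of size at most $2\,\mathrm{OPT}_\epsilon$ can be computed in randomized time polynomial in $|I|$ and $1/\epsilon$. No randomized polynomial time algorithm achieves a factor below 2, unless $\mathrm{NP}\subseteq\mathrm{BPP}$.*

Lemma 4.1 bounds the cost from both sides and allows negative lengths, so it also covers maximization and lower-bound constraints. It covers independent sets as well. These are the restrictions to $[n]$ of the bases of $(A\ \ I_r)$, where the new columns get zero cost and length. We thus obtain, for linear matroids, a randomized FPTAS for the most profitable independent set within a budget, and for the cheapest independent set that meets a demand. For matroids given by an oracle, both problems have no randomized FPTAS [DKS2].

# 5 $d$ Objectives

One-exact $\epsilon$-Pareto sets for spanning trees were known to be computable in polynomial time for fixed $d$ and fixed $\epsilon$ [HB+, GRSZ]. We remove the restriction on $\epsilon$.

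**Theorem 5.1.** *Consider $d$ positive linear objectives on the spanning trees of a graph, or on the bases of a matrix over the rationals or a finite field. A one-exact $\epsilon$-Pareto set can be computed, with probability at least $3/4$, in time $(|I|/\epsilon)^{O(d)}$.*

*Proof.* Let the objectives be $\ell,c_1,\dots,c_{d-1}$. For each $i$ choose a value $C_i$ among the numbers $c_i(e)$; there are at most $n^{d-1}$ choices in all. For each choice, replace by zero every column with $c_i(e)>C_i$ for some $i$, and round each $c_i$ to $c'_i$ as in Lemma 4.1.

Let $\Gamma=\lfloor r^2/\epsilon\rfloor+1$ and $c'(e)=\sum_i\Gamma^{i-1}c'_i(e)$. Every base has $c'_i(B)<\Gamma$, so $c'(B)$ determines all the numbers $c'_i(B)$. Solve the Exact problem for $c'$ and every target $0\le b<\Gamma^{d-1}$, with amplified success probability, and output all the bases found.

Given $B^*$, take $C_i=\max_{e\in B^*}c_i(e)$ and $b=c'(B^*)$. As in Lemma 4.1, the base $B$ returned by this call satisfies $\ell(B)\le\ell(B^*)$ and $c_i(B)\le(1+\epsilon)c_i(B^*)$ for every $i$. ∎

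*Remark* 5.2. The algorithms of this paper become deterministic if some language in $\mathrm{DTIME}(2^{O(n)})$ requires circuits of size $2^{\Omega(n)}$. Once an instance and its optimum are fixed, the success of Algorithm Scaling is decided by a polynomial size circuit in the random bits. It then suffices to try all seeds of the generator of [IW] and keep the shortest answer.

# 6 Conclusion

We showed that a shortest base of exactly prescribed cost in a linear matroid can be found in randomized polynomial time, with unary costs and binary lengths. This gives a randomized FPTAS for the Constrained Spanning Tree problem. It also brings the optimal factor 2 for small bi-objective Pareto sets of spanning trees within randomized fully polynomial time.

Three questions remain. The first is whether the randomness can be removed without a complexity assumption. The second concerns efficiency. Our polynomial has high degree, mainly because of the parameters $D$ and $\binom{3k}k$, and a practical scheme would probably need new ideas. The third is whether the Exact problem with binary lengths can be solved in randomized polynomial time for perfect matchings or for linear matroid intersection. Lemma 3.8 relies on an arbitrary random change of basis, and the generating polynomials of those problems do not have this symmetry.
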